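# Nondegenerate Poincaré–Einstein metrics are dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Poincaré–Einstein metric of dimension at least four with smooth conformal infinity is a limit of nondegenerate ones. There is no assumption on curvature, topology or Yamabe type, and the conformal infinity need only be changed on an arbitrarily small open subset of each boundary component. Consequently, the set of conformal classes that can be filled in on a given manifold lies in the closure of its interior.

## 1. Introduction

Let $\bar M$ be a compact connected manifold of dimension $n+1\ge4$, with interior $M$, nonempty boundary $\Sigma$ and boundary defining function $x$. A *Poincaré–Einstein* (PE) metric is a metric $g$ on $M$ with $\mathrm{Ric}_g=-ng$ such that $x^2g$ extends to a $C^2$ metric on $\bar M$. The induced conformal class $[\gamma]$ on $\Sigma$ is its *conformal infinity*, which we always assume to be smooth. The metric is *nondegenerate* if $P=\Delta_L+2n$ has no $L^2$ kernel on symmetric 2-tensors, where $\Delta_L$ is the Lichnerowicz Laplacian.

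Nondegeneracy is the basic hypothesis of the deformation theory of PE metrics. We settle the question of whether it is generic.

**Previous results.**

- Graham–Lee [GL], Biquard [B1] and Lee [L] showed that every conformal class near that of a nondegenerate metric has a PE filling. They proved nondegeneracy under curvature hypotheses, such as nonpositive sectional curvature.
- For $\pi_1(\bar M,\Sigma)=0$, Anderson [A1] proved that the moduli space is a Banach manifold and that $g\mapsto[\gamma]$ is Fredholm of index zero. Its image, if nonempty, is therefore at least a variety of finite codimension ([A2, §2], [MP, §2]). The Sard–Smale theorem does not produce a nondegenerate metric, because values outside the image count as regular.
- Degenerate metrics exist. One occurs in the AdS–Schwarzschild family [A2, Example 2.3], and Delay [D] has recently constructed whole families of them.
- For compact Einstein manifolds with boundary at finite distance, An–Huang [AH3] proved generic regularity of the boundary map in dimension three, and under sign conditions in higher dimensions.

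To my knowledge it was not known, in any dimension $n+1\ge4$, whether a manifold that carries a PE metric carries even one nondegenerate PE metric.

By [CDLS, Theorem A], after a $C^1$ change of collar that is the identity on $\Sigma$, a PE metric has the *normal form*
$$g=x^{-2}(dx^2+G_x),\qquad G_x=\gamma+O(x^2).$$
Here $G_x$ is smooth in $y\in\Sigma$, $x$ and $x^n\log x$, and the logarithm is absent for odd $n$. Fix a cutoff $\chi(x)$ supported in the collar and equal to $1$ near $x=0$. For a symmetric 2-tensor $f$ on $\Sigma$, put $e(f)=\chi x^{-2}f$.

**Theorem 1.** *Let $g$ be a PE metric in normal form, and let $U\subset\Sigma$ be an open set that meets every component of $\Sigma$. There are nondegenerate PE metrics*
$$g^{(i)}=g+e(f^{(i)})+u^{(i)}$$
*such that $f^{(i)}\in C_c^\infty(U)$, $f^{(i)}\to0$ in $C^\infty(\Sigma)$, and $\sup_M x^{-2}|\nabla^lu^{(i)}|_g\to0$ for every $l$.*

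**Corollary 2.** *(a) Nondegenerate metrics are open and dense among PE metrics on $M$, for the topology of smooth convergence of the conformal infinity and uniform convergence of the metric with all its covariant derivatives.*

*(b) The set of smooth conformal classes on $\Sigma$ that have a PE filling on $M$ is contained in the closure of its interior.*

Indeed, invertibility of $P:H^2\to L^2$ is an open condition, which gives (a). For (b), apply [L, Theorem A] at each $g^{(i)}$.

**Method.** The strategy is that of An and Huang [AH1] for static vacuum extensions. They pass to a point where the nullity is locally constant, differentiate the kernel twice along localized perturbations, and finish by unique continuation from a small piece of the boundary.

Their perturbations move the boundary, which is impossible at infinity. We use perturbations of the conformal infinity concentrated at scale $\varepsilon$. At order $\varepsilon^{2n}$, the second variation gives an algebraic equation for the leading coefficient of a kernel element, and that equation has no nonzero solution (§4). Related coefficients occur as double-stress-tensor terms in holography [KPPV]. A Runge approximation argument (§5) removes the need for a hypothesis on $\pi_1(\bar M,\Sigma)$.

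## 2. Linear theory

### 2.1. Notation

Put $D=x\partial_x$. Components of tensors near $\Sigma$ are taken in the frame $x\partial_x,\ x\partial_{y_i}$. The spaces $W^{l,p}$, $H^l$ and $C^{l,\alpha}$ are the intrinsic ones of $(M,g)$. Write $C^{l,\alpha}_\mu=x^\mu C^{l,\alpha}$ and $C^\infty_\mu=\bigcap_lC^{l,\alpha}_\mu$.

Let $\mathcal A^\mu_j$ consist of the tensors that remain in $C^\infty_\mu$ after at most $j$ Lie derivatives along smooth vector fields on $\bar M$ tangent to $\Sigma$. Then $\mathcal A^\mu_j\subset\mathcal A^{\mu-1}_{j+1}$. Put $\mathcal A^\mu=\bigcap_j\mathcal A^\mu_j$. Let $\mathcal Y$ be the space of symmetric 2-tensors with components in $x^2C^\infty(\bar M)+\mathcal A^{5/2}$.

Call a metric *admissible* if near $\Sigma$ it differs from some $x^{-2}(dx^2+\gamma)$ by an element of $\mathcal Y$. Such a metric has a $C^{2,1/2}$ compactification, and PE metrics in normal form are admissible. Our perturbations lie in
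$$\mathcal T=\{e(f)+u:\ f\in C_c^\infty(U),\ u\in\mathcal Y\}.$$
We call $f$ the boundary value of $e(f)+u$.

Let $E(g)=\mathrm{Ric}_g+ng$, and set
$$\tau a=a-\tfrac12(\operatorname{tr}a)g,\qquad \beta=\delta\tau,\qquad (a,b)=\int_M\langle\tau a,b\rangle,\qquad |a|_2=\sum_{i\le2}|\nabla^ia|.$$
The linearization of $E$ is $L=\frac12P-\delta^*\beta$. Since $E(x^{-2}(dx^2+\gamma))=\mathrm{Ric}_\gamma$, every admissible $g$ satisfies $E(g)\in\mathcal Y$ and $L\mathcal T\subset\mathcal Y$.

In a boundary chart,
$$L=\sum_{j+|\nu|\le2}\ell_{j\nu}(x,y)D^j(x\partial_y)^\nu,\qquad \ell_{j\nu}-\ell_{j\nu}(0,y)\in\mathcal A^1. \tag{1}$$
The $\ell_{j\nu}(0,y_0)$ are the constant coefficients of $L$ for the hyperbolic metric $x^{-2}(dx^2+\gamma(y_0))$. The same holds for $P$.

Thus, on $\mathcal A^\mu$ modulo $\mathcal A^{\mu+1}$, these operators act by their indicial operators. For $P$ this is $-D^2+nD+c$, where $c=0$ on trace-free tangential tensors, $c=n+1$ on mixed components, and $c=2n$ on the two remaining components ([GL], [MP, §2]). For tangential $v$, the Gauss and Riccati equations give
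$$(Lv)_{00}\equiv-\tfrac12D(D-2)\operatorname{tr}v,\qquad (Lv)^\circ\equiv-\tfrac12D(D-n)v^\circ, \tag{2}$$
where $\circ$ denotes the trace-free tangential part.

### 2.2. Quoted results

**(F)** [L, Theorems A and C, Proposition D]. Call the following spaces *good*: $C^{l,\alpha}_\mu$ with $0<\mu<n$, and $x^{-a}W^{l,p}$ with $1<p<\infty$ and $0<n/p-a<n$. For admissible $g$, the operator $P$ is Fredholm of index zero from a good space of order $l+2$ to the corresponding space of order $l$. Its kernel is the $L^2$ kernel $K=K(g)$, so its range is $K^\perp$. On hyperbolic space $K=0$.

The case $l>0$ follows from $l=0$ by interior estimates. A consequence of (F) is that if $v$ lies in one good space and $Pv$ in another, then $v$ also lies in the second. Let $\mathsf G$ be the inverse of $P$ on $K^\perp$, extended by zero on $K$.

**(U)** [B2, Théorèmes 2 and 3]. Let $g$ be PE in normal form. If $Lv=0$, $v(\partial_x,\cdot)=0$ and $|v|=o(x^n)$ near a point of $\Sigma$, then $v=0$ near that point.

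**(X)** ([AH2]; see [AH1, Theorem 2.5]). On a connected, simply connected analytic Riemannian manifold, let $v$ be an analytic symmetric 2-tensor. A solution $X$ of $\mathcal L_Xg=v$ on a nonempty connected open set extends uniquely to a global solution.

This applies to solutions of $Pv=0$ on an Einstein manifold, since $g$ and $v$ are analytic in harmonic coordinates.

**(Q)** [AS, Lemma 20.8]. Let $q:\mathbb R^N\to\mathbb R^d$ be a quadratic map. Suppose that every nontrivial linear combination of its components has positive index at least $d$. Then $q$ has a *regular zero*, that is, a zero at which $dq$ is onto.

### 2.3. Boundary regularity

**Lemma 3.** *Let $g$ be admissible and let $v$ lie in a good space.*

*(a) If $1<\mu<n$ and $Pv\in\mathcal A^\mu_j$, then $v\in\mathcal A_j^\mu$.*

*(b) If $Pv\in\mathcal Y$, then $v\in\mathcal Y$.*

*(c) If $Pv\in\mathcal A^{n+1/2}$, then $v\in x^ne(\kappa_v)+\mathcal A^{n+1/2}$ for a smooth trace-free tensor $\kappa_v$ on $\Sigma$.*

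*Proof.* (a) The case $j=0$ follows from (F). Assume the statement for $j-1$, and let $Y$ be tangent to $\Sigma$. Then $\mathcal L_Yv\in C^\infty_{\mu-1}$ lies in a good space. The commutator $[P,\mathcal L_Y]$ is an operator in $D$ and $x\partial_y$ with coefficients in $\mathcal A^0$. Hence $P\mathcal L_Yv\in\mathcal A^\mu_{j-1}$, and so $\mathcal L_Yv\in\mathcal A^\mu_{j-1}$.

(b) Since $2$ is not an indicial root, we can subtract a tensor with components in $x^2C^\infty(\bar M)$ to arrange $Pv\in\mathcal A^{5/2}$. Now apply (a).

(c) By (a), $v\in\mathcal A^{n-1/2}$, so $(-D^2+nD+c)v\in\mathcal A^{n+1/2}$. Integrate this ODE. The only indicial root in $[n-\frac12,n+\frac12]$ is the simple root $n$, on trace-free tangential tensors. ∎

Using a cutoff, (c) also applies to tensors defined only near $\Sigma$.

### 2.4. Variational identities

From now on $g$ is admissible and Einstein. Then
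$$\beta L=0,\qquad L\delta^*=0,\qquad \beta P=(\nabla^*\nabla+n)\beta,\qquad \operatorname{tr}P=(\nabla^*\nabla+2n)\operatorname{tr}.$$
For $v$ in $L^2$ or $C^\infty_2$, it follows that
$$\beta Pv=0\ \Longrightarrow\ \beta v=0\ \text{ and }\ Lv=\tfrac12Pv. \tag{3}$$
Elements of $K$ are trace-free and divergence-free, and are annihilated by $L$.

Let $\mathcal G(g)=(\tau E(g))^{\sharp\sharp}\,dV_g$, the gradient of the action $-\int(R+n(n-1))\,dV$. Using its derivatives at $g$, define
$$S_j(a_1,\dots,a_j)=\int_M\mathcal G^{(j-1)}(a_1,\dots,a_{j-1})\cdot a_j .$$
Thus $S_2(a,b)=(La,b)$, and $S_3(a,a,b)=(E''(a,a),b)$ if $La=0$. We have
$$|S_j(a_1,\dots,a_j)|\le C\int_M\prod_i|a_i|_2 .$$
The form $S_j$ is symmetric whenever the right side is finite. For compact supports it is a derivative of the action, and the general case follows by cutoff.

Diffeomorphism invariance says that $\int\mathcal G(\tilde g)\cdot\mathcal L_X\tilde g=0$ for every metric $\tilde g$ and compactly supported $X$. Differentiating twice gives
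$$S_3(\mathcal L_Xg,a,b)=-(La,\mathcal L_Xb)-(Lb,\mathcal L_Xa). \tag{4}$$
By approximation, (4) holds for $X\in C^\infty_{n+1/2}$ when $a,b$ are both in $\mathcal T$ or both in $H^2$.

Let $a\in e(f)+C^{2,\alpha}_2$, and let $v$ be as in Lemma 3(c) with $\beta v=0$ near $\Sigma$. Integration by parts over $\{x\ge x_1\}$, with $x_1\to0$, gives Green's formula
$$(La,v)-(a,Lv)=-\frac n2\int_\Sigma\langle f,\kappa_v\rangle\,dV_\gamma . \tag{5}$$
Only $\frac12\nabla^*\nabla$ contributes, because the trace and the normal components of $v$ are $o(x^n)$.

### 2.5. Unique continuation and duality

**Lemma 4.** *Let $\Omega\subset M$ be an open set containing a collar of $\Sigma$. Suppose that $Pv=0$ and $\beta v=0$ on $\Omega$, that $v$ is $L^2$ near $\Sigma$, and that $\kappa_v|_U=0$. Then $\kappa_v=0$, and $v=\mathcal L_Zg$ near $\Sigma$ for some $Z\in C^\infty_{n+1/2}$. Moreover, $Z$ continues as a solution of this equation along every path in $\Omega$ that starts near $\Sigma$.*

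*Proof.* The condition on $\kappa_v$ says that $|v|=o(x^n)$ at the points of $U$. The statement is therefore invariant under a $C^1$ change of collar, and we may use the normal form.

For $X=aD+Y$ with $Y$ tangential, the components of $\mathcal L_Xg$ involving $\partial_x$ are, up to nonzero factors,
$$\partial_xa\qquad\text{and}\qquad\partial_xY+x\operatorname{grad}_{G_x}a.$$
The normal components of $v$ lie in $\mathcal A^{n+1/2}$. Integrating from $x=0$, we find $Z\in\mathcal A^{n+1/2}$ such that $\tilde v=v-\mathcal L_Zg$ is tangential. By (U), $\tilde v$ vanishes near a point of each component of $\Sigma$.

Apply (X) to $v$ on the universal cover of a component of the collar. It gives $\tilde v=\mathcal L_Xg$ there, with $X=aD+Y$ vanishing near a boundary point. Since $\tilde v$ is tangential, $a=a(y)$ and $\partial_xY=-x\operatorname{grad}_{G_x}a$. Hence $Y$ has a smooth boundary value $Y_0$, and $|\tilde v|\to0$ gives $\mathcal L_{Y_0}\gamma=2a\gamma$.

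A conformal Killing field that vanishes on an open set vanishes identically. Thus $Y_0=0$, $a=0$ and $X=0$. So $v=\mathcal L_Zg\in\mathcal A^{n+1/2}$ near $\Sigma$. The last assertion follows from (X). ∎

Define
$$\mathcal Z=\{k\in\mathcal T:Lk=0\},\qquad K^0=K^0(g)=\{h\in K:\kappa_h|_U=0\}.$$
Let $\{h_j\}$ be a basis of a complement of $K^0$ in $K$. By (5), there are $f_j\in C_c^\infty(U)$ with $(Le(f_i),h_j)=\delta_{ij}$. For $b\in\mathcal T$, set
$$b'=b-\sum_j(Lb,h_j)\,e(f_j),\qquad r=-2\mathsf GLb',\qquad k=b'+r. \tag{6}$$
Then $Lb'\perp K$ by (5), $r\in\mathcal Y$ by Lemma 3, and $k\in\mathcal Z$ by (3).

**Lemma 5.** *Let $T$ lie in $\mathcal A^{2n}$, or be a compactly supported element of $H^{-2}$. If $(T,k)=0$ for all $k\in\mathcal Z$, then there is $v\in L^2$ with*
$$Lv=\tfrac12Pv=T,\qquad\beta v=0,\qquad\kappa_v|_U=0.$$

*Proof.* The space $\mathcal Z$ contains $K$, and it contains $\mathcal L_Xg$ for compactly supported $X$. Hence $T\perp K$ and $\beta T=0$. By (F), or its dual statement for $P:L^2\to H^{-2}$, we can solve $\frac12Pv=T$, and (3) applies.

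Subtract an element of $K$ so that $\int_\Sigma\langle f_j,\kappa_v\rangle=0$ for all $j$. Given $f\in C^\infty_c(U)$, let $k$ be given by (6) with $b=e(f)$. Applying (5) to $k$ and $v$ gives $\int_\Sigma\langle f,\kappa_v\rangle=0$. ∎

## 3. Curves of Einstein metrics and proof of Theorem 1

Define the quadratic map
$$q:\mathcal Z\to(K^0)^*,\qquad q(k)(h)=S_3(h,k,k).$$
The integral converges because $K^0\subset\mathcal A^{n+1/2}$ by Lemma 4. If $K^0=0$, every $k\in\mathcal Z$ counts as a regular zero.

**Lemma 6.** *Let $k$ be a regular zero of $q$ and let $l\ge1$. There is a curve of Einstein metrics $g_s\in g+\mathcal T$ with $g_0=g$ and $\dot g=k$, such that $K^0(g_s)=0$ for small $s\ne0$. It is smooth in $g+e(\mathcal F)+C^{l+2,\alpha}_2$ for a finite-dimensional space $\mathcal F\subset C_c^\infty(U)$. If $K^0=0$, the boundary value of $\ddot g$ is a linear combination of the $f_j$.*

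Dots denote derivatives at $s=0$.

*Proof.* Choose an affine family $k(t)\in\mathcal Z$, $t\in\mathbb R^{\dim K^0}$, with $k(0)=k$ and such that $t\mapsto q(k(t))$ has invertible derivative at $0$. For $u\in C^{l+2,\alpha}_2\cap K^\perp$, put
$$b=g+sk(t)+\sum_jc_je(f_j),\qquad F(s,t,c,u)=E(b+u)+\delta^*_{b+u}\beta_bu\in C^{l,\alpha}_2.$$
The map $F$ is smooth near the origin. Its derivative in $(c,u)$ there is $\sum c_jLe(f_j)+\frac12Pu$, which is an isomorphism onto $(K^0)^\perp$.

We can therefore solve $F\in K^0$ for $(c,u)$ as a function of $(s,t)$. Since $Lk(t)=0$, the solution is $O(s^2)$. For $h\in K^0$, (5) then gives
$$(F,h)=\tfrac12s^2q(k(t))(h)+O(s^3).$$
Divide by $s^2$ and apply the implicit function theorem again. This gives $t(s)$, with $t(0)=0$, for which $F=0$. Put $g_s=b+u$.

By the Bianchi identity, $\omega=\beta_bu$ satisfies $(\nabla^*\nabla-\mathrm{Ric})\omega=0$ for the metric $g_s$. Since $\mathrm{Ric}_{g_s}<0$ and $\omega\to0$ at infinity, the maximum principle gives $\omega=0$, as in [B1]. So $g_s$ is Einstein.

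Next we show that $u\in\mathcal Y$. Interior estimates give $u\in C^\infty_2$. The equation reads $P_bu=-2E(b)+\mathcal R(u)$, where $\mathcal R$ is at least quadratic in $u,\nabla u,\nabla^2u$. If $u\in\mathcal A^2_j$, then $\mathcal R(u)\in\mathcal A^4_j\subset\mathcal A^3_{j+1}$, so $u\in\mathcal A^2_{j+1}$ by Lemma 3(a). Hence $\mathcal R(u)\in\mathcal A^4$, and $u\in\mathcal Y$ by Lemma 3(b).

Finally, for small $s\neq0$ the derivative of $F$ in $(t,c,u)$ is onto. Every element of its range has the form $L_{g_s}(e(f)+u')+\delta_{g_s}^*\omega'$, with $f\in C_c^\infty(U)$ and $u',\omega'=O(x^2)$. By (5) for $g_s$, this range is orthogonal to $K^0(g_s)$. Hence $K^0(g_s)=0$. ∎

The next two propositions are proved in §4 and §5.

**Proposition 7.** *If $K^0=0$ and $K\ne0$, then along some curve from Lemma 6 there are arbitrarily small $s$ with $\dim K(g_s)<\dim K$.*

**Proposition 8.** *The map $q$ always has a regular zero.*

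**Proof of Theorem 1.** Fix $l\ge1$ and $\epsilon>0$. Consider the Einstein metrics $g+e(f)+u\in g+\mathcal T$ with
$$\|f\|_{C^l}+\|u\|_{C^{l+2,\alpha}_2}<\epsilon.$$
Among them choose $g'$ with $\dim K(g')$ minimal. Curves through $g'$ given by Lemma 6 stay in this set for small $s$, and $\dim K$ is upper semicontinuous along them.

By Proposition 8 and Lemma 6, we may therefore assume $K^0(g')=0$. Proposition 7 and minimality then give $K(g')=0$. Now let $l\to\infty$ and $\epsilon\to0$. ∎

## 4. The kernel cannot persist: proof of Proposition 7

Suppose that $K^0=0$, and that $\dim K(g_s)\ge\dim K>0$ for all small $s$ along every curve from Lemma 6.

Fix $0\ne h\in K$ and a point of $U$ where $\kappa_h\ne0$. Choose coordinates $y$ centred there, with
$$\gamma_{ij}(0)=\delta_{ij},\qquad \kappa_h(0)=2\operatorname{diag}(\lambda_1,\dots,\lambda_n),\qquad \sum_i\lambda_i=0,\qquad\lambda\ne0 .$$
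The order of the eigenvalues is arbitrary. Write $z=(x,y)$. Let $\zeta(z)$ be a cutoff equal to $1$ near $0$ and supported in the chart, over $U$. Let $\Sigma_0\subset U$ be a compact set over which $\zeta$ and all the $e(f_j)$ are supported.

### Step 1. Two differentiations of the kernel

Let $k\in\mathcal Z$, and let $g_s$ be its curve. There is a unique $h_s\in h+(K^\perp\cap C^{2,\alpha}_2)$ with $P_{g_s}h_s\in K$, and it is smooth in $s$. As $h$ ranges over $K$, these tensors form a space of dimension $\dim K$ that contains $K(g_s)$. Our assumption forces equality. Thus $P_{g_s}h_s=0$, and hence $\mathcal G'_{g_s}h_s=0$.

Differentiating the first equation and using $\dot h\perp K$ gives
$$\|\dot h\|_{H^2}\le C\|x^nk\|_{H^2}, \tag{7}$$
with $C$ independent of $k$. Differentiating the second gives
$$\mathcal G'\dot h+\mathcal G''(h,k)=0. \tag{8}$$
Pairing (8) with $h$ shows that $S_3(h,h,k)=0$ for every $k\in\mathcal Z$. By Lemmas 5 and 3, there is $w\in\mathcal A^n$ with
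$$Lw=-E''(h,h),\qquad\kappa_w|_U=0. \tag{9}$$

We improve the decay of $w$ by a change of gauge. Suppose $w\in\mathcal A^\mu$ locally over $U$, with $n<\mu\le2n$; this holds for $\mu=n+\frac12$. Integrating in $x$ as in Lemma 4, subtract $\mathcal L_Xg$ with $X\in\mathcal A^\mu$ so that the normal components of $w$ lie in $\mathcal A^{\mu+1}$. The roots in (2) are all less than $\mu$, and $E''(h,h)\in\mathcal A^{2n}$. Hence (9) gives $w\in\mathcal A^{\min(\mu+1,2n)}$.

After finitely many steps we reach $\mu=2n$. The components of $E''(h,h)$ lie in $x^{2n}C^\infty+\mathcal A^{2n+1/2}$, so one more step gives
$$w\in x^{2n}e(\hat\kappa)+\mathcal A^{2n+1/2} \tag{10}$$
for some smooth $\hat\kappa$. Now cut off the total vector field. We obtain a global solution $w\in\mathcal A^n$ of (9) that satisfies (10) over a neighbourhood $U'$ of $\Sigma_0$. It does not depend on $k$.

Differentiate $\mathcal G'_{g_s}h_s=0$ twice and pair with $h$:
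$$S_4(h,h,k,k)+2S_3(h,k,\dot h)+S_3(h,h,\ddot g)=0 .$$
The boundary value of $\ddot g$ is supported in $\Sigma_0$, so $|w|_2|\ddot g|_2$ is integrable. Also $\mathcal G'\ddot g=-\mathcal G''(k,k)$. Therefore
$$S_3(h,h,\ddot g)=-S_2(w,\ddot g)=S_3(w,k,k).$$
We conclude that, for every $k\in\mathcal Z$,
$$S_4(h,h,k,k)+2S_3(h,k,\dot h)+S_3(w,k,k)=0. \tag{11}$$

### Step 2. Concentrating solutions

Let $\phi$ be the exponentially decaying solution of
$$D^2\phi=nD\phi+x^2\phi,\qquad\phi(0)=1. \tag{12}$$
It is a multiple of $x^{n/2}$ times the Bessel function $K_{n/2}(x)$. Near $0$, $\phi-1\in x^2C^\infty+\mathcal A^{5/2}$.

On the half-space $\mathbb H$ with metric $x^{-2}(dx^2+dy^2)$, consider tangential tensors with components
$$\mathbf k_{ij}=\operatorname{Re}\int e^{\mathrm i\xi\cdot y}\phi(|\xi|x)A_{ij}(\xi)\,d\xi . \tag{13}$$
Here $A\in C_c^\infty(\mathbb R^n\setminus0)$ is symmetric and trace-free, with $A\xi=0$. These tensors are trace-free and divergence-free, and $P$ acts on their components as the scalar Laplacian. Hence $L\mathbf k=0$. For every $N$, the derivative $D^j(x\partial_y)^\nu\mathbf k$ is $O((1+|z|)^{-N})$, and it is $O(x(1+|z|)^{-N})$ if $(j,\nu)\ne0$.

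Let $b_\varepsilon\in\mathcal T$ have components $\zeta(z)\mathbf k_{ij}(z/\varepsilon)$. We claim that
$$|\nabla^iLb_\varepsilon|\le C_{i,N}\,x\,(1+|z|/\varepsilon)^{-N}. \tag{14}$$
Subtract the hyperbolic operator from (1). The coefficient differences are $O(|z|)$, so the terms with $(j,\nu)\ne0$ are bounded by
$$C|z|\,\frac x\varepsilon\,(1+|z|/\varepsilon)^{-N-1}.$$
The coefficient $\ell_{00}(0,y)$ annihilates tangential tensors, because $Le(f)\in\mathcal Y$. So the undifferentiated term has a factor $x$, as does $[L,\zeta]$. The same bounds hold after differentiation, which proves (14).

Apply (6) to $b_\varepsilon$, obtaining $b'_\varepsilon$, $r_\varepsilon$ and $k_\varepsilon\in\mathcal Z$. By (14), $(Lb_\varepsilon,h_j)=O(\varepsilon^{n+1})$. Choose $p\in(1,2)$ with $n/p=n-\frac14$. Since $dV_g$ is comparable to $x^{-n-1}dx\,dy$, scaling gives
$$\|x^{n-1/2}Lb'_\varepsilon\|_{W^{i,p}}=O(\varepsilon^{n+1/2})$$
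for every $i$. This weight is good, so
$$\|x^{n-1/2}r_\varepsilon\|_{W^{i,p}}=O(\varepsilon^{n+1/2}). \tag{15}$$

Away from $\Sigma_0$ we need more decay. Put $\theta_0=1$. Choose $\theta_1,\dots,\theta_{n-1}\in C^\infty(\bar M)$ that vanish on the supports of $\zeta$ and the $e(f_j)$, such that $\theta_{j-1}=1$ near $\operatorname{supp}\theta_j$ and $\theta:=\theta_{n-1}$ equals $1$ near $\Sigma\setminus U'$. Then
$$P(\theta_jr_\varepsilon)=[P,\theta_j]\,\theta_{j-1}r_\varepsilon,$$
and the commutator has coefficients $O(x)$. The weights $a=n-\frac12-j$ are good for $0\le j\le n-1$, and (15) controls the projections to $K$. By induction,
$$\|x^{1/2}\theta r_\varepsilon\|_{W^{i,p}}=O(\varepsilon^{n+1/2}).$$

Set $\|a\|_*=\|x^na\|_{H^2}+\|x^{n/2}\theta a\|_{H^2}$. Since $p<2$ and $g$ has bounded geometry, $W^{i,p}\subset H^2$ for large $i$. We have proved
$$\|b_\varepsilon\|_*=O(\varepsilon^n),\qquad\|k_\varepsilon-b_\varepsilon\|_*=O(\varepsilon^{n+1/2}). \tag{16}$$

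### Step 3. The limiting identity

By (10) and $w\in\mathcal A^n$, we have $|S_3(w,a,b)|\le C\|a\|_*\|b\|_*$. The same bound holds for $S_4(h,h,a,b)$, and $|S_3(h,a,v)|\le C\|a\|_*\|v\|_{L^2}$. Let $\dot h_\varepsilon$ correspond to $k_\varepsilon$. By (7) and (16), replacing $k_\varepsilon$ by $b_\varepsilon$ in (11), while keeping $\dot h_\varepsilon$, causes an error $o(\varepsilon^{2n})$.

Pull back by $z\mapsto\varepsilon z$. The metrics converge locally smoothly to the hyperbolic metric, and
$$\varepsilon^{-n}h\to\mathbf h=x^{n-2}\kappa_h(0),\qquad\varepsilon^{-2n}w\to\mathbf w=x^{2n-2}\hat\kappa(0).$$
On the support of $b_\varepsilon$, these rescaled tensors and their covariant derivatives are uniformly $O(x^n)$ and $O(x^{2n})$, respectively. By (7), a subsequence of $\varepsilon^{-n}\dot h_\varepsilon$ converges weakly in $H^2_{\rm loc}$ to some $\mathbf v\in H^2(\mathbb H)$.

For the rest of this section, all operators are those of $\mathbb H$. Define $J$ by $(Ja,\cdot)=S_3(\mathbf h,a,\cdot)$. Equations (8) and (9) give
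$$L\mathbf v=-J\mathbf k,\qquad L\mathbf w=-E''(\mathbf h,\mathbf h).$$
Divide (11) by $\varepsilon^{2n}$. The outer terms converge by dominated convergence. In the middle term, $\varepsilon^{-n}\mathcal G''(h,b_\varepsilon)$ converges strongly in $L^2$. Hence
$$S_4(\mathbf h,\mathbf h,\mathbf k,\mathbf k)+2(J\mathbf k,\mathbf v)+S_3(\mathbf w,\mathbf k,\mathbf k)=0.$$

By (3), $\mathbf v'=-2P^{-1}J\mathbf k$ also solves $L\mathbf v'=-J\mathbf k$. Symmetry of $L$ gives $(J\mathbf k,\mathbf v)=(J\mathbf k,\mathbf v')$. Thus the quadratic form
$$Q(a)=S_4(\mathbf h,\mathbf h,a,a)+S_3(\mathbf w,a,a)-4(Ja,P^{-1}Ja)$$
**vanishes on every tensor of the form (13).** It is bounded with respect to $\|x^na\|_{H^2}$.

### Step 4. The Kasner model

Put
$$\sigma^2=\frac{n|\lambda|^2}{4(n-1)},\qquad V=x^{-n}-t^2\sigma^2x^{n},\qquad a_i=V^{1/n}\exp\Big(\frac{\lambda_i}{\sigma}\operatorname{artanh}(t\sigma x^n)\Big),$$
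and $\mathbf g_t=x^{-2}dx^2+\sum a_i^2dy_i^2$. We use only Taylor coefficients at $t=0$, which are defined on all of $\mathbb H$.

Since $\prod a_i=V$, the Einstein equations for $\mathbf g_t$ are
$$D(VD\log a_i)=nV,\qquad\sum_i\big(D^2\log a_i+(D\log a_i)^2\big)=n.$$
They follow from
$$VD\log a_i=\tfrac1nDV+nt\lambda_i,\qquad D^2V=n^2V,\qquad (DV)^2=n^2V^2+4n^2t^2\sigma^2.$$

At $t=0$ we have $\partial_t\mathbf g_t=\mathbf h$. Both $\partial_t^2\mathbf g_t$ and $\mathbf w$ are tangential solutions of $Lv=-E''(\mathbf h,\mathbf h)$ whose components are constant multiples of $x^{2n}$. By (2) they are equal. Consequently, at $t=0$,
$$\partial_t\mathcal G'_{\mathbf g_t}=\mathcal G''(\mathbf h,\cdot),\qquad \partial_t^2\mathcal G'_{\mathbf g_t}=\mathcal G'''(\mathbf h,\mathbf h,\cdot)+\mathcal G''(\mathbf w,\cdot). \tag{17}$$

Perturb $\mathbf g_t$ by $a_2a_3\Psi(x,y_1)(dy_2\otimes dy_3+dy_3\otimes dy_2)$. This is odd under each of the reflections in $y_2$ and $y_3$, so only the $23$ component of $E$ changes to first order. If $\Gamma$ is the $(y_2,y_3)$ block of the metric, the corresponding block of the Ricci endomorphism is $-\frac12\operatorname{div}(\Gamma^{-1}\nabla\Gamma)$, taken entry by entry.

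Let $\vartheta=\log(a_2/a_3)$. The variation of the $23$ entry of $\Gamma^{-1}\nabla\Gamma$ is $e^{-\vartheta}(\nabla\Psi+\Psi\nabla\vartheta)$. The function $\vartheta$ is harmonic, and $D\vartheta=nt(\lambda_2-\lambda_3)/V$. So the orthonormal $23$ component of the variation of $E$ is
$$\tfrac12\big(\nabla^*\nabla+|\nabla\vartheta|^2\big)\Psi .$$

Let $\varpi=x^{-2}\cos y_1\,(dy_2\otimes dy_3+dy_3\otimes dy_2)$. For functions $\psi,\varphi$ of $x$, we obtain
$$\mathcal G'_{\mathbf g_t}(\psi\varpi)\cdot(\varphi\varpi)=\varphi\,(\tilde N(t)\psi)\cos^2y_1\,\frac{dx}{x}\,dy, \tag{18}$$
where $\tilde N(t)=m_tN(t)m_t$, $m_t=(x^2a_2a_3)^{-1}$, and
$$N(t)=-DVD+Va_1^{-2}+n^2t^2(\lambda_2-\lambda_3)^2V^{-1}.$$
Write $N(t)=\sum t^jN_j$ and $\tilde N(t)=\sum t^j\tilde N_j$. Then
$$N_0=x^{-n}(-D^2+nD+x^2),\qquad N_1=-2\lambda_1x^2,$$
$$N_2=\sigma^2Dx^nD+\Big(2\lambda_1^2-\frac{n-2}{n}\sigma^2\Big)x^{n+2}+n^2(\lambda_2-\lambda_3)^2x^n .$$
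By (12), $N_0\phi=0$, and $N_0\phi_1+N_1\phi=0$ for
$$\phi_1=\frac{\lambda_1}{n+1}\,x^n(n\phi-D\phi).$$

Expand $m_t^{-1}(\phi+t\phi_1)=\phi+t\psi_1+t^2\psi_2+\cdots$. Each $\psi_j$ is $O(x^{jn})$ at $0$ and decays exponentially at infinity. Applying $\tilde N(t)$ and comparing coefficients gives
$$N_0\psi_1+\tilde N_1\phi=0,\qquad N_0\psi_2+\tilde N_1\psi_1+\tilde N_2\phi=N_2\phi+N_1\phi_1. \tag{19}$$
Since $\beta(\psi_1\varpi)=0$, the first equation says that $\frac12P(\psi_1\varpi)=-J(\phi\varpi)$.

### Step 5. Evaluation of $Q$

Let $0\ne\eta\in C_c^\infty(\mathbb R^n)$ be real and even. Put $\rho(y)=\int e^{\mathrm i\xi\cdot y}\eta(\xi)\,d\xi$ and $\rho_R=\rho(\cdot/R)$. For $\xi$ near $e_1$, choose smooth orthonormal vectors $e_2(\xi),e_3(\xi)\perp\xi$ that equal $e_2,e_3$ at $\xi=e_1$. For large $R$, let $\mathbf k_R$ be given by (13) with
$$A(\xi)=R^n\eta(R(\xi-e_1))\,\big(e_2(\xi)\otimes e_3(\xi)+e_3(\xi)\otimes e_2(\xi)\big).$$
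By Plancherel's theorem,
$$\|x^n\rho_R\phi\varpi\|_{H^2}=O(R^{n/2}),\qquad\|x^n(\mathbf k_R-\rho_R\phi\varpi)\|_{H^2}=O(R^{n/2-1}).$$
Each derivative of $\rho_R$ gains a factor $x/R$. Since $P^{-1}$ is bounded,
$$\|2P^{-1}J(\rho_R\phi\varpi)+\rho_R\psi_1\varpi\|_{H^2}=O(R^{n/2-1}).$$
Now (17) and (18) give
$$0=\lim_{R\to\infty}\frac{Q(\mathbf k_R)}{R^n\|\rho\|_{L^2}^2}=\int_0^\infty(\phi\tilde N_2\phi+\psi_1\tilde N_1\phi)\frac{dx}x=\int_0^\infty\phi\,(N_2\phi+N_1\phi_1)\frac{dx}x. \tag{20}$$
The last equality follows from (19) by integration by parts; the boundary terms are $O(x^n)$.

Define, with the measure $dx/x$ on $(0,\infty)$,
$$I_0=\int x^n\phi^2,\qquad I_1=\int x^n(D\phi)^2,\qquad I_2=\int x^{n+2}\phi^2 .$$
Multiplying (12) by $x^n\phi$ and by $x^nD\phi$ and integrating gives
$$I_1+I_2=n^2I_0,\qquad 3nI_1=(n+2)I_2.$$
Also $\int\phi N_1\phi_1=-\frac{3n+2}{n+1}\lambda_1^2I_2$. So (20) reads
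$$0=n^2I_0(\lambda_2-\lambda_3)^2-\sigma^2\Big(I_1+\frac{n-2}nI_2\Big)-\frac n{n+1}\lambda_1^2I_2 .$$
Dividing by $I_2>0$, we obtain
$$\frac{2(2n+1)}{3n}(\lambda_2-\lambda_3)^2=\frac13|\lambda|^2+\frac n{n+1}\lambda_1^2. \tag{21}$$

This holds for every ordering of the eigenvalues. If $n\ge4$, then $\lambda_2,\lambda_3,\lambda_4$ are three real numbers at equal positive distances from each other, which is impossible. If $n=3$, sum (21) over cyclic orderings and use $\sum_{i<j}(\lambda_i-\lambda_j)^2=3|\lambda|^2$. This gives $\frac{14}3|\lambda|^2=\frac74|\lambda|^2$, contradicting $\lambda\ne0$. ∎

## 5. Arbitrary topology: proof of Proposition 8

We show that for every $0\neq h\in K^0$, the form $q_h(k)=S_3(h,k,k)$ has infinite positive index on $\mathcal Z$. This suffices. By compactness of the unit sphere of $K^0$, there is then a single finite-dimensional subspace of $\mathcal Z$ on which every such $q_h$ has positive index at least $\dim K^0$, and (Q) applies.

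### Step 1. Two different continuations

By Lemma 4, $h=\mathcal L_Zg$ near $\Sigma$, and $Z$ continues along every path. If all continuations agreed, then $h=\mathcal L_Xg$ globally with $X\in C^\infty_{n+1/2}$. This would give $\|h\|_{L^2}^2=2\int\langle\delta h,X\rangle=0$. (In particular, $K^0=0$ when $\pi_1(\bar M,\Sigma)=0$.)

So two paths from the collar to some point $o$ give different germs $X_1,X_2$. Put $Y=X_2-X_1$. After moving $o$ slightly, $Y(o)\ne0$. Fix a cutoff $\theta$ equal to $1$ near $o$ and supported where both $X_i$ are defined. Then
$$\hat h_i=h-\mathcal L_{\theta X_i}g$$
vanishes on a fixed ball about $o$.

Let $B_1,B_2$ be disjoint small closed balls near $o$. Shrink the collar, and deform the two paths to disjoint embedded arcs joining it to $B_1$ and $B_2$, with interiors avoiding the collar and both balls. This is possible because $\dim M\ge4$. Let $\Lambda$ be the union of the closed collar, the arcs and the balls.

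Continuation of $Z$ is single-valued near $\Lambda$. Extend it to a smooth vector field $X$ on $M$. Then $X=X_i$ near $B_i$, and $h'=h-\mathcal L_Xg$ has compact support in an open set $O\Subset M\setminus\Lambda$. By (4),
$$q_h(k)=S_3(h',k,k)\qquad(k\in\mathcal Z).$$
The right side is continuous in $k|_O\in H^2(O)$.

### Step 2. Runge approximation

*Claim: if $k\in H^2(M)$ and $Lk$ is supported in $B_1\cup B_2$, then $k|_O$ is an $H^2(O)$ limit of elements of $\mathcal Z$.*

A functional on $H^2(O)$ that annihilates $\mathcal Z$ has the form $(T,\cdot)$, with $T\in H^{-2}$ supported in $\bar O$. Let $v$ be given by Lemma 5. By Lemma 4 on $M\setminus\bar O$ and by (X), $v$ is a Lie derivative of $g$ near each $B_i$. Since $\beta Lk=0$, we get $(T,k)=(v,Lk)=0$. The Hahn–Banach theorem proves the claim.

It therefore suffices to find such tensors $k$ spanning spaces of arbitrarily large dimension on which $S_3(h',k,k)$ is positive definite. We may vary the balls.

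Let $k=k_1+k_2$, where $k_i\in H^2$ and $Lk_i=T_i$ is supported in $B_i$. Applying (4) to $X-\theta X_1$ and to $X-\theta X_2$ gives
$$S_3(h',k,k)=S_3(\hat h_1,k_1,k_1)+2S_3(\hat h_1,k_1,k_2)+S_3(\hat h_2,k_2,k_2)+2(T_2,\mathcal L_Yk_1). \tag{22}$$
We will make the last term dominant.

### Step 3. Euclidean sources

Fix disjoint closed balls $B_1^0,B_2^0\subset\mathbb R^{n+1}$. For $\rho\in C_c^\infty(\operatorname{int}B_i^0)$, let $\Pi[\rho]$ be the divergence-free symmetric tensor whose only nonzero components are
$$\Pi_{11}=\partial_2^2\rho,\qquad\Pi_{22}=\partial_1^2\rho,\qquad\Pi_{12}=\Pi_{21}=-\partial_1\partial_2\rho.$$
Since $\tau^{-1}\Pi=\Pi-\frac1{n-1}(\operatorname{tr}\Pi)g$, integration by parts gives
$$\begin{aligned}\mathfrak b(\rho_1,\rho_2)&:=\iint\langle\Pi[\rho_2](z),\tau^{-1}\Pi[\rho_1](z')\rangle\,\partial_{Y(o)}|z-z'|^{1-n}\,dz\,dz'\\&=\frac{n-2}{n-1}\iint\rho_2(z)\,\Phi(z-z')\,\rho_1(z')\,dz\,dz',\end{aligned}$$
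where $\Phi=\partial_{Y(o)}(\partial_1^2+\partial_2^2)^2|z|^{1-n}$.

The function $\Phi$ does not vanish identically off the origin, because $|\xi|^2$ does not divide $(Y(o)\cdot\xi)(\xi_1^2+\xi_2^2)^2$. It is analytic there and homogeneous of negative degree, hence unbounded at $0$. Translates of $\Phi$ with distinct poles in $B_1^0$ are therefore linearly independent on $B^0_2$. Thus $\mathfrak b$ has infinite rank.

Given $N$, choose $N$-dimensional spaces $\mathcal S_i\subset C_c^\infty(\operatorname{int}B^0_i)$ on which the pairing $\mathfrak b$ is nondegenerate. As a quadratic form on $\mathcal S_1\oplus\mathcal S_2$, it has signature $(N,N)$.

### Step 4. Transplanting the sources

Use normal coordinates at $o$, and let $B_i=\varepsilon B_i^0$. The rescaled metrics $g^\varepsilon_{ab}(z)=g_{ab}(\varepsilon z)$ converge smoothly to the Euclidean metric.

Let $\mathcal X_i$ be a closed complement of the infinitesimal rigid motions in the space of $H^1$ vector fields on $B_i^0$. For small $\varepsilon$, Korn's inequality gives
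$$\|W\|_{H^1}\le C\|\mathcal L_Wg^\varepsilon\|_{L^2}\qquad(W\in\mathcal X_i).$$
For $\rho_i\in\mathcal S_i$, let $\Pi_i^\varepsilon$ be the $L^2(B_i^0,g^\varepsilon)$ projection of $\Pi[\rho_i]$ onto the orthogonal complement of $\{\mathcal L_Wg^\varepsilon:W\in\mathcal X_i\}$. The pairing of $\Pi[\rho_i]$ with $\mathcal L_Wg^\varepsilon$ is $o(1)\|W\|_{H^1}$. Hence $\Pi_i^\varepsilon\to\Pi[\rho_i]$ in $L^2$.

Define $T_i\in L^2(M)$, supported in $B_i$, by letting $\tau T_i$ have coordinate components $\varepsilon^{-n-1}\Pi_i^\varepsilon(z/\varepsilon)$. Put $k_i=2\mathsf GT_i$.

The $T_i$ are bounded in $L^1$, so the $k_i$ are bounded in $H^2$ outside any fixed ball about $o$. The first three terms on the right of (22) are therefore $O(1)$.

Near $o$, $\mathsf G$ is a classical pseudodifferential operator with principal symbol $|\xi|^{-2}$. Its kernel and the first derivatives of its kernel are thus asymptotic at the diagonal to those of $c|z-z'|^{1-n}\,\mathrm{Id}$, with $c>0$. It follows that the right side of (22) equals
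$$\varepsilon^{-n}\big(4c\,\mathfrak b(\rho_1,\rho_2)+o(1)\big).$$
For small $\varepsilon$, this form has positive index $N$ on $\mathcal S_1\oplus\mathcal S_2$.

Finally, require that $T_i\perp K$, and that $\Pi_i^\varepsilon\perp\mathcal L_Wg^\varepsilon$ for all infinitesimal rigid motions $W$. These are at most
$$d=2\dim K+(n+1)(n+2)$$
linear conditions. They imply $\beta T_i=0$ in distributions, and hence $Lk_i=T_i$ by (3). So Step 2 applies, and $q_h$ has positive index at least $N-d$. Since $N$ is arbitrary, Proposition 8 follows. This completes the proof of Theorem 1. ∎
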